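\documentclass[letterpaper,11pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\DontPrintSemicolon
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\tO}{\tilde{O}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Aadd}{\mathcal A_{\mathrm{add}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\E}{\mathbb E}

\title{Adversarially Robust Spectral Sparsifiers with Worst-Case\\ Update Time via Dense--Sparse Trade-offs}
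\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A spectral sparsifier is a sparse reweighted subgraph that approximates the Laplacian quadratic form of a graph, and hence all of its cuts. Abraham, Durfee, Koutis, Krinninger, and Peng (FOCS 2016) maintained a $(1\pm\eps)$-spectral sparsifier under edge insertions and deletions in polylogarithmic amortized time, against an oblivious adversary. They asked whether the time bound can be made worst-case. Later worst-case algorithms lose either an $n^{o(1)}$ factor in time and size or a polylogarithmic factor in accuracy. A very recent algorithm reaches accuracy $1\pm\eps$ against an adaptive adversary, again in amortized time.

We maintain a $(1\pm\eps)$-spectral sparsifier with $\tO(n/\eps^2)$ edges in $\tO(1/\eps)$ \emph{worst-case} time per update, where $\tO$ hides factors polylogarithmic in the number $n$ of vertices. The same bound holds for the number of changes to the sparsifier. The algorithm succeeds with high probability against an adaptive adversary that sees all of its past random bits.

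Our starting point is the dense--sparse trade-off that Ben-Eliezer, Eden, and Onak introduced for robust moment estimation. We store low-degree parts of the graph exactly. High-degree parts change slowly, so we resample them rarely, a few neighborhoods at a time.
\end{abstract}

\section{Introduction}

Graph sparsification lets an algorithm for cuts, flows, or linear systems work on a sparse graph in place of a dense one. Every $n$-vertex graph has a reweighted subgraph with $O(n/\eps^2)$ edges that preserves its Laplacian quadratic form within a factor of $1\pm\eps$ \cite{ST11,BSS12}. When the graph changes by edge insertions and deletions, one would like to keep such a subgraph up to date at small cost.

Two properties matter if the sparsifier is to serve as a subroutine. The first is correctness against an \emph{adaptive} adversary, whose updates may depend on earlier outputs. This is difficult for sparsifiers because the output is itself a random sample, and the adversary can delete precisely the sampled edges. The second is a \emph{worst-case} bound on the update time and on the \emph{recourse}, the number of changes to the output per update. Without it, one update may replace the whole sparsifier and stall every algorithm that runs on top of it.

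Abraham, Durfee, Koutis, Krinninger, and Peng~\cite{ADKKP} gave the first fully dynamic $(1\pm\eps)$-sparsifiers with $\poly(\log n,1/\eps)$ update time. They assume an oblivious adversary, and for spectral sparsifiers their bound is amortized. Bernstein et al.~\cite{BBG} obtained a worst-case version with $n^{o(1)}$ overhead in time and size. They also gave the first algorithms against an adaptive adversary, with a polylogarithmic approximation factor in the spectral case. Meierhans, Probst Gutenberg, and Saranurak~\cite{MPS} reached a polylogarithmic approximation with polylogarithmic worst-case time and recourse. Most recently, the preprint~\cite{ASR} achieved accuracy $1\pm\eps$ against an adaptive adversary in $\poly(\log n,1/\eps)$ amortized time. These results leave the following question.\footnote{For an oblivious adversary the question is due to Abraham et al.~\cite{ADKKP}. See also Section~1.1 of the full version of~\cite{BBG}, which answers it up to $n^{o(1)}$ factors.}
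\begin{center}
\emph{Can a $(1\pm\eps)$-spectral sparsifier be maintained in polylogarithmic worst-case\\ update time, and can this be done against an adaptive adversary?}
\end{center}

We answer both parts affirmatively. Our proof uses three outside results: static expander decomposition, Cheeger's inequality, and the matrix Freedman inequality.

\section{Overview of Our Contribution}

\subsection{Our results}

Here is a short form of our result. Theorem~\ref{thm:main} gives the precise statement.

\begin{theorem}[Main result, short form]\label{thm:short}
A $(1\pm\eps)$-spectral sparsifier with $\tO(n/\eps^2)$ edges can be maintained under edge insertions and deletions with $\tO(1/\eps)$ worst-case update time and recourse, with high probability, against an adaptive adversary.
\end{theorem}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|l|}
\hline
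\textbf{Source} & \textbf{Accuracy} & \textbf{Adversary} & \textbf{Size} & \textbf{Update time}\\ \hline
\cite{ADKKP} & $1\pm\eps$ & oblivious & $\tO(n)$ & $\tO(1)$ amortized\\ \hline
\cite{BBG} & $1\pm\eps$ & oblivious & $n2^{O(\sqrt{\log n})}$ & $2^{O(\log^{3/4}n)}$ worst-case\\ \hline
\cite{BBG} & $\polylog n$ & adaptive & $\tO(n)$ & $\tO(1)$ amortized\\ \hline
\cite{MPS} & $\polylog n$ & adaptive & $\tO(n)$ & $\tO(1)$ worst-case\\ \hline
\cite{ASR} & $1\pm\eps$ & adaptive & $\tO(n)$ & $\tO(1)$ amortized\\ \hline
Theorem~\ref{thm:short} & $1\pm\eps$ & adaptive & $\tO(n)$ & $\tO(1)$ worst-case\\ \hline
\end{tabular}
\caption{Fully dynamic spectral sparsifiers, for constant $\eps$ and polynomially bounded weights.}
\label{table:results}
\end{table}

Table~\ref{table:results} compares the theorem with earlier work. To our knowledge, the worst-case bound is new for spectral sparsifiers even with an oblivious adversary, and new for cut sparsifiers with an adaptive one. The closest result is \cite[Theorem~1.1]{ASR}, which has priority for accuracy $1\pm\eps$ against an adaptive adversary. We compare only with the statement of that theorem and do not use it. Our logarithmic factors are large, and we have not tried to reduce them.

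The theorem also implies that a \emph{deterministic} algorithm with unrestricted running time achieves the same size and worst-case recourse (Corollary~\ref{cor:det}).

\subsection{Our techniques}

Ben-Eliezer, Eden, and Onak~\cite{BEO} estimate moments of an adaptively updated vector by separating two regimes. A sparse vector is stored exactly. The moments of a dense vector change slowly, so an old estimate stays valid for a long interval, and the randomized estimator is consulted only once per interval. We apply this trade-off to vertex neighborhoods. Their estimator hides its randomness through differential privacy. We have to publish our sample, so we rely on fresh randomness instead.

\paragraph{The two regimes.}
We first consider graphs of maximum degree $\Delta$ and allow an additive error of $\eta\Delta$ in operator norm, in the spirit of Bansal, Svensson, and Trevisan~\cite{BST}. Fix a threshold $k=\tO(\eta^{-2})$. If $\Delta\le k$, we keep every edge. Otherwise we sample edges at rate $k/\Delta$. Roughly $\eta k$ updates \emph{at every vertex} then change the error by only $O(\eta\Delta)$, even if all of them delete sampled edges. So we act only once per interval of roughly $\eta k$ updates. Each time, we \emph{refresh} $O(\log n)$ vertices by resampling all of their edges. This takes $\tO(k)$ time, which is $\tO(1/\eta)$ per update.

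\paragraph{Choosing what to refresh.}
In each interval we mark two vertices: the one with the most updates since its last refresh, and the one whose degree is estimated worst. A marked vertex is refreshed at once, and again after $1,2,4,\ldots$ intervals. This doubling schedule is the \emph{proactive resampling} of Bernstein et al.~\cite{BBG}, developed further in~\cite{BSS22,HP}. We use it, together with a matrix martingale, to control the error in the adjacency matrix.

The degrees need a separate argument, because refreshing a vertex disturbs the degrees of its neighbors. The adjacency bound implies that many refreshes together disturb only a few degrees by much. Always repairing the worst degree therefore keeps every degree accurate. This is a variant of the game of emptying the fullest cup, from Dietz and Sleator~\cite{DS} and Levcopoulos and Overmars~\cite{LO}.

\paragraph{From additive to multiplicative error.}
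As in Spielman and Teng~\cite{ST11}, additive error suffices for edges that lie inside an expander. We recompute expander decompositions in the background, following Overmars and van Leeuwen~\cite{OvL}, and assign each edge to exactly one expander or to a small buffer. The edges assigned to an expander need not form an expander themselves. They can thus move from an old decomposition to a new one individually, and no edge is ever counted twice.

Deletions damage expanders. The usual remedy is expander pruning~\cite{SW}, which was made worst-case in~\cite{MPS}. We need only a weaker guarantee, and it has a short proof. When an edge is deleted, we run a few short random walks from it and evict the edges at which they end.

\subsection{Pseudocode}\label{sec:pseudocode}

Algorithm~\ref{alg:main} is the main algorithm, for unweighted graphs. It handles the $t$-th update in \emph{step} $t$. Each insertion creates a new edge object, even if the same pair of vertices was adjacent before. The \emph{stamp} of an edge is the last step in which it was inserted or evicted.

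There is a \emph{job} $(q,r)$ for each power of two $q\ge2$ and each positive multiple $r$ of $q$. It is \emph{live} in steps $r+1,\ldots,r+4q$. Its input $E_{q,r}$ consists of the edges that received a stamp during steps $r-q+1,\ldots,r$ and are present at the end of step $r$. The job partitions $E_{q,r}$ into expanders, which we call \emph{clusters}.

At the end of step $t$, a present edge with stamp $s$ has a \emph{home}. If $t-s<4$, the home is the \emph{buffer}. Otherwise, let $q$ be the power of two with $2q\le t-s<4q$, and let $r=q\lceil s/q\rceil$. The home is then the cluster of job $(q,r)$ that contains the edge. The auxiliary graph $\Gamma$ has an edge $\{(u,Z),(v,Z)\}$ for every present edge $\{u,v\}$ whose home is a cluster $Z$.

\begin{algorithm}[ht]
\caption{Robust spectral sparsification}\label{alg:main}
\textbf{Parameters:} number $n$ of vertices, bound $m$ on the number of updates, accuracy $\eps$\;
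$\phi\leftarrow$ the value in Corollary~\ref{cor:decomp};\quad $\ell\leftarrow\lceil 8\phi^{-2}\ln n\rceil$;\quad $\rho\leftarrow\Theta(\log n)$\;
$\eta\leftarrow\eps/(64(\ell+1)^2\log m)$\;
$\Aadd\leftarrow$ the algorithm of Lemma~\ref{lem:additive} with error $\eta$, run on $\Gamma$\;
\ForEach{step $t$}{
 Apply the update; if it inserts an edge, stamp that edge with $t$\;
 \ForEach{live job $(q,r)$}{
  \lIf{$t\le r+q/2$}{continue partitioning $E_{q,r}$ into clusters}
  \lElseIf{$t\le r+q$}{replay the next two of the updates $r+1,r+2,\ldots$}
  \lElse{replay update $t$}
  \ForEach{deletion just replayed whose edge $e$ lies in a cluster $Z$ of this job}{
   For each $j=0,\ldots,\ell$, run $\rho$ walks of length $j$ from $e$ in $Z$ (Section~\ref{sec:change})\;
   Evict the last edge of each walk, and stamp it with $t$ if it is present\;
  }
 }
 Update the homes and pass the changes in $\Gamma$ to $\Aadd$\;
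 Output the buffer edges, with weight $1$, and the weighted edges kept by $\Aadd$\;
}
\end{algorithm}

The subroutine $\Aadd$ is built from Algorithm~\ref{alg:core}, which handles a graph $G$ of bounded degree. That algorithm groups updates into \emph{blocks} of length $b$, and $G_t$ denotes its input graph after block $t$. \emph{Round} $t$ works on $G_t$ and runs in the background during block $t+1$. It produces an outdated copy $S_t$ of the graph and a sample $F_t\subseteq S_t$. A published set $P$ follows the sample gradually.

The \emph{age} of a vertex in round $t$ is $t-s$, where $s\le t$ is the last round in which the vertex was marked. Vertices that have never been marked have no age. The vertices in $R_t$ are \emph{refreshed} in round $t$. A pair of vertices that meets $R_t$ is \emph{owned} in that round by its smallest endpoint in $R_t$.

\begin{algorithm}[ht]
\caption{Additive sparsification for bounded degree}\label{alg:core}
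\textbf{Parameters:} degree bound $\Delta$, error $\eta$, $\Lambda=\Theta(\log n)$, a large constant $C$\;
$\beta\leftarrow\eta/(100\Lambda^5)$;\quad $k\leftarrow$ the least power of two that is at least $C\Lambda/\beta^2$\;
\lIf{$\Delta\le k$}{always output $G$ itself}
\Else{
 $p\leftarrow k/\Delta$;\quad $b\leftarrow\lfloor\beta k/(136\Lambda)\rfloor$;\quad $S_0,F_0,P\leftarrow\emptyset$\;
 Always output $P\cap G$, with weight $1/p$ on each edge\;
 \ForEach{round $t=1,2,\ldots$}{
  Mark a vertex maximizing $c_{t-1}(v)$ and one maximizing $|\delta_{t-1}(v)|$ (see \eqref{eq:defs})\;
  $R_t\leftarrow$ the vertices whose age is in $\{0,1,2,4,8,\ldots\}$\;
  On pairs that miss $R_t$, let $S_t$ agree with $S_{t-1}$ and $F_t$ with $F_{t-1}$\;
  On pairs that meet $R_t$, let $S_t$ agree with $G_t$, and let $F_t$ contain each such edge of $G_t$ independently with probability $p$\;
  \ForEach{$v\in R_t$}{
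   Change $P$ from $F_{t-1}$ to $F_t$ on the pairs owned by $v$, alternating removals and additions for as long as both remain\;
  }
 }
}
\end{algorithm}

\section{Preliminaries}

\subsection{Basic notation and terms}

Graphs are undirected and simple, and we identify an unweighted graph with its edge set. We write $A_G$ for the adjacency matrix of $G$ and $L_G$ for its Laplacian, so that
\[x^\top L_Gx=\sum_{\{u,v\}\in G}w_{uv}(x_u-x_v)^2.\]
For matrices, $\|\cdot\|$ is the operator norm. We write $\one_R$ for the indicator vector of a set $R$, and $\one_v$ when $R=\{v\}$. Logarithms written $\log$ are in base two.

\begin{definition}[Spectral sparsifier]
A reweighted subgraph $H$ of $G$ is a \emph{$(1\pm\eps)$-spectral sparsifier} of $G$ if $|x^\top(L_H-L_G)x|\le\eps\cdot x^\top L_Gx$ for every vector $x$.
\end{definition}

\subsection{Adversarially robust dynamic algorithms}

\begin{definition}[Adaptive adversary]
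The graph is initially empty. In each step, the adversary inserts or deletes one edge, and the algorithm responds with a list of changes to its output graph. The adversary is computationally unbounded. It sees the memory of the algorithm and all random bits drawn so far, but no future random bits.
\end{definition}

A nonempty initial graph can be inserted edge by edge. We assume a known bound $m$ on the number of updates, with $2\le m\le\poly(n)$. \emph{With high probability} means with probability at least $1-n^{-c}$, for a constant $c$ of our choice on which other constants may depend.

Each subroutine draws its own random bits, so we may treat the rest of the algorithm as part of its adversary. For the analysis, a background task that reaches its deadline unfinished is completed immediately. We show that with high probability this never happens.

\subsection{Expanders}

For a vertex set $Y$, let $\vol(Y)$ be the sum of its degrees. An unweighted graph $Z$ without isolated vertices is a \emph{$\phi$-expander} if at least $\phi\cdot\min\{\vol(Y),\vol(V(Z)\setminus Y)\}$ edges leave each $Y\subseteq V(Z)$.

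\begin{fact}[Cheeger's inequality; see \cite{Chung}]\label{fact:cheeger}
If $Z$ is a $\phi$-expander with degree matrix $D_Z$, then the second largest eigenvalue of $D_Z^{-1/2}A_ZD_Z^{-1/2}$ is at most $1-\phi^2/2$.
\end{fact}

\begin{theorem}[Expander decomposition \cite{SW}]\label{thm:SW}
There is a randomized algorithm that, given $\phi\in(0,1)$ and a graph with $M$ edges, does the following with probability $1-1/\poly(M)$. In time $O(\phi^{-1}M\log^4M)$, it partitions the vertices so that each part is a single vertex or induces a $\phi$-expander, and $O(\phi M\log^3M)$ edges join different parts.
\end{theorem}

\begin{corollary}\label{cor:decomp}
There is $\phi=\Theta(1/\log^3n)$ such that, with high probability and in time $\tO(M)$, any $M$ edges on $n$ vertices can be partitioned into $\phi$-expanders $Z$ with $\sum_Z|V(Z)|=O(n\log n)$.
\end{corollary}

\begin{proof}
Choose $\phi$ so that Theorem~\ref{thm:SW} leaves at most half of the edges between parts. Apply it to the remaining edges as long as there are more than $n$ of them. This takes $O(\log n)$ applications, and each yields vertex-disjoint expanders. Finally, make each remaining edge an expander by itself.
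\end{proof}

\subsection{Matrix martingales}

\begin{theorem}[Matrix Freedman inequality \cite{Tropp}]\label{thm:freedman}
Let $Y=\sum_iY_i$ be a finite sum of martingale differences that are symmetric $d\times d$ matrices. Suppose that $\|Y_i\|\le a$ and $\|\sum_i\E_{i-1}[Y_i^2]\|\le\sigma^2$ always hold, where $\E_{i-1}$ is the expectation given the past. Then for $u>0$,
\[\Pr[\|Y\|\ge u]\le 2d\exp\left(-\frac{u^2/2}{\sigma^2+au/3}\right).\]
\end{theorem}

\section{Robust Sparsification with Additive Error}

In this section the input is an unweighted graph on a vertex set $U$, controlled by an adaptive adversary. Both $|U|$ and the number of updates are at most $\poly(n)$. Fix an integer $\Lambda=\Theta(\log n)$ such that these two quantities and $n$ are at most $2^{\Lambda-2}$.

\begin{lemma}[Bounded degree]\label{lem:core}
Let $\eta\in(0,1)$, and suppose that the maximum degree of $G$ never exceeds $\Delta$. With high probability, Algorithm~\ref{alg:core} spends $\tO(1/\eta)$ time on every update, and its output $H$ is always a reweighted subgraph of $G$ with $\tO(\eta^{-2})$ edges at each vertex and
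\[\|L_H-L_G\|\le\eta\Delta.\]
\end{lemma}

\subsection{A tool for bounding counters}

The algorithm tracks two quantities per vertex and repeatedly resets the largest of each. One deterministic lemma will bound both.

Consider vectors $z_0=0,z_1,\ldots,z_T\in\R^U$, sets $R_1,\ldots,R_T\subseteq U$, and a number $\theta>0$. A \emph{jump} is a vertex $v$ together with an interval $(s,t]$ of rounds such that
\[v\notin R_{s+1}\cup\dots\cup R_t\qquad\text{and}\qquad|z_t(v)-z_s(v)|\ge\theta.\]
A family of jumps is \emph{disjoint} if jumps of the same vertex have disjoint intervals.

\begin{lemma}\label{lem:cups}
Suppose that
\begin{enumerate}
\item[(a)] each $R_t$ contains a vertex $v_t$ that maximizes $|z_{t-1}(v)|$;
\item[(b)] $|z_t(v)|\le\theta$ for all $v\in R_t$;
\item[(c)] every disjoint family of jumps within $w$ consecutive rounds has at most $w/8$ members.
\end{enumerate}
Then $\|z_t\|_\infty\le2\Lambda\theta$ for all $t$.
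\end{lemma}

\begin{proof}
We show by induction on $j$ that, for every $t$, at most $|U|/4^j$ vertices have $|z_t(v)|>(2j+1)\theta$. The lemma follows by taking $j=\lceil\Lambda/2\rceil$, and the case $j=0$ is trivial. Assume the claim for $j$, and let $h=(2j+1)\theta$ and $a=\lfloor|U|/4^j\rfloor$. If $a=0$ we are done. Otherwise fix $t$ and let $t_0=\max\{0,t-2a\}$.

We first find $t'\in[t_0,t]$ with $\|z_{t'}\|_\infty\le h+\theta$. If $t_0=0$, take $t'=0$. Otherwise, suppose there is no such $t'$. By (a), each of the $2a$ rounds $r\in(t_0,t]$ has $|z_{r-1}(v_r)|>h+\theta$. Let $s_r$ be the last round $s\in(t_0,r-1]$ with $v_r\in R_s$, and let $s_r=t_0$ if there is none. There are two cases.
\begin{itemize}
\item If $|z_{s_r}(v_r)|\le h$, then $v_r$ has a jump on $(s_r,r-1]$.
\item If $|z_{s_r}(v_r)|>h$, then $s_r=t_0$ by (b). So $v_r$ is one of the at most $a$ vertices above $h$ at time $t_0$, and $r$ is the first round after $t_0$ whose set contains it. This case occurs at most $a$ times.
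\end{itemize}
We obtain at least $a$ jumps, and they are disjoint because $v_r\in R_r$. Condition (c) allows only $a/4$, a contradiction.

Now let $|z_t(v)|>h+2\theta$. Let $s$ be the last round in $(t',t]$ with $v\in R_s$, and let $s=t'$ if there is none. Then $|z_s(v)|\le h+\theta$, so $v$ has a jump on $(s,t]$. By (c), there are at most $2a/8\le|U|/4^{j+1}$ such vertices.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:core}}

In the sparse regime $\Delta\le k$ the lemma is immediate, since $k=\tO(\eta^{-2})$. Assume from now on that $\Delta>k$. The parameters satisfy
\begin{equation}\label{eq:params}
b\ge1,\qquad 136\Lambda b\le\beta k\le\beta\Delta,\qquad \sqrt k\ge1/\beta\ge2\Lambda+2.
\end{equation}
At most $\Lambda$ different ages trigger a refresh, and at most two vertices have any given age. Hence $|R_t|\le2\Lambda$.

Let $\tau_t(v)$ be the last round $s\le t$ with $v\in R_s$, or $0$ if there is none. By construction, a pair $\{u,v\}$ lies in $S_t$ if and only if it lies in $G_s$ for $s=\max\{\tau_t(u),\tau_t(v)\}$. We define the \emph{backlog}, the \emph{adjacency error}, and the \emph{degree error} by
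\begin{equation}\label{eq:defs}
\begin{aligned}
c_t(v)&=\text{the number of updates at $v$ in blocks }\tau_t(v)+1,\ldots,t,\\
X_t&=p^{-1}A_{F_t}-A_{S_t},\\
\delta_t&=X_t\one_U.
\end{aligned}
\end{equation}
The graphs $S_t$ and $G_t$ differ on at most $c_t(v)$ pairs at $v$. We bound the three quantities in this order.

\begin{lemma}[Backlog]\label{lem:backlog}
In every execution, $c_t(v)\le32\Lambda b$ for all $t$ and $v$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cups} to $z_t=c_t$ with $\theta=16b$. Condition (a) holds because marked vertices have age $0$. Condition (b) holds because $c_t$ vanishes on $R_t$. The updates in $w$ blocks have $2bw$ endpoints in total, and each jump accounts for at least $16b$ of them. This gives (c).
\end{proof}

\begin{lemma}[Adjacency error]\label{lem:adjacency}
With high probability, every round $t$ has $\|X_t\|\le\Lambda\beta\Delta$, and $|\delta_t(v)|\le\beta\Delta$ for all $v\in R_t$.
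\end{lemma}

\begin{proof}
In round $s$, the algorithm tosses a coin $\xi\in\{0,1\}$ of mean $p$ for each edge of $G_s$ that meets $R_s$. The history at the end of block $s$ determines $G_s$, the marks of round $s$, and $R_s$. Given this history, the coins of round $s$ are independent. We give the coin for $\{u,v\}$ the two \emph{labels} $(u,\tau_s(u))$ and $(v,\tau_s(v))$. If $u$ owns the edge, its label $(u,s)$ is the \emph{owner label}.

Fix $t$, and call the labels $(v,\tau_t(v))$ \emph{current}. A coin tossed in round $s\le t$ has two current labels exactly when neither endpoint is refreshed in $(s,t]$. So there is one such coin for each edge of $S_t$, there are no others, and this coin decides whether the edge lies in $F_t$.

For each of the at most $\Lambda$ ages $a\in\{0,1,2,4,\ldots\}$ below $t$, define
\[J_a=\{(u,s):\ t-\max\{a,1\}<s\le t\text{ and $u$ has age $a$ in round $s$}\}.\]
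These sets are disjoint, and they have two properties.
\begin{enumerate}
\item[(i)] \emph{Every current label $(u,s)$ with $s\ge1$ lies in some $J_a$.} Let $a$ be the age of $u$ in round $s$. Whether or not $u$ is marked again, it is refreshed again by round $s+\max\{a,1\}$. Since the label is current, that round is later than $t$.
\item[(ii)] \emph{Each vertex occurs at most once in $J_a$.} This is clear for $a=0$. Suppose that $a\ge1$ and $(u,s),(u,s')\in J_a$ with $s<s'$. Then $u$ was marked in round $s'-a$, and $s-a<s'-a\le t-a<s$. So its age in round $s$ was less than $a$, a contradiction.
\end{enumerate}

We now use matrices indexed by all labels in $U\times\{0,\ldots,t\}$. Let
\[Y_a=\sum(\xi/p-1)\,(\one_\alpha\one_{\alpha'}^\top+\one_{\alpha'}\one_\alpha^\top),\]
where the sum is over the coins $\xi$ whose owner label $\alpha$ lies in $J_a$, and $\alpha'$ is the other label of $\xi$. By (i), $X_t$ is the principal submatrix of $\sum_aY_a$ on the current labels. Therefore $\|X_t\|\le\sum_a\|Y_a\|$, whichever labels turn out to be current.

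The labels of a coin, and whether it contributes to $Y_a$, are determined before its round begins. Index the terms by rounds and vertex pairs, with a zero term wherever no coin contributes. Then $Y_a$ is a sum of martingale differences of norm at most $1/p$. The conditional expectation of the square of a contributing term is $(1/p-1)(\one_\alpha\one_\alpha^\top+\one_{\alpha'}\one_{\alpha'}^\top)$.

We count the terms of $Y_a$ that involve a given label $(v,s)$. It is the owner label in at most $\Delta$ terms. In any other such term, the owner $u$ is adjacent to $v$ in some $G_{s'}$ with $\tau_{s'}(v)=s$. Thus $u$ is adjacent to $v$ in $G_s$, or the pair $\{u,v\}$ was updated in blocks $s+1,\ldots,s'$. Apply Lemma~\ref{lem:backlog} to the largest $s'\le t$ with $\tau_{s'}(v)=s$. It shows that there are at most $\Delta+32\Lambda b\le2\Delta$ possible owners, and by (ii) each contributes at most one term. The sum of the conditional expectations of the squares is therefore diagonal, with entries at most $3\Delta/p=3\Delta^2/k$. Theorem~\ref{thm:freedman} gives
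\[\Pr[\|Y_a\|\ge\beta\Delta]\le2\cdot2^{2\Lambda}\exp\left(-\frac{\beta^2k}{6+2\beta/3}\right)\le2^{2\Lambda+1}e^{-C\Lambda/7}.\]

Finally, let $v\in R_t$. All edges of $S_t$ at $v$ receive new coins in round $t$. Given the history before that round, $\delta_t(v)$ is a sum of at most $\Delta$ independent terms $\xi/p-1$. Theorem~\ref{thm:freedman} with $d=1$ shows that $|\delta_t(v)|>\beta\Delta$ has probability at most $2e^{-C\Lambda/7}$. For large $C$, a union bound over $t$, $a$, and $v$ completes the proof.
\end{proof}

\begin{lemma}[Degree error]\label{lem:degree}
If the event of Lemma~\ref{lem:adjacency} occurs, then $\|\delta_t\|_\infty\le16\Lambda^4\beta\Delta$ for all $t$.
\end{lemma}

\begin{proof}
Let $B=\Lambda\beta\Delta$. We apply Lemma~\ref{lem:cups} to $z_t=\delta_t$ with $\theta=8\Lambda^2B$. Condition (a) holds by the marking rule, and (b) holds by Lemma~\ref{lem:adjacency}. It remains to check (c).

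Let $s<t$ and $R=R_{s+1}\cup\dots\cup R_t$. The matrix $X_t-X_s$ vanishes on pairs that miss $R$. So for $v\notin R$, the difference $\delta_t(v)-\delta_s(v)$ equals coordinate $v$ of $(X_t-X_s)\one_R$. It follows that
\begin{equation}\label{eq:drift}
\sum_{v\notin R}(\delta_t(v)-\delta_s(v))^2\le(2B)^2|R|\le8\Lambda B^2(t-s).
\end{equation}

Different jumps have different intervals, so we use the dyadic argument of Rademacher and Menshov. Take a disjoint family of $g$ jumps within $w$ consecutive rounds. Split the interval of each jump into at most $2\Lambda$ dyadic intervals $(i2^j,(i+1)2^j]$. By Cauchy--Schwarz, the squared changes of the degree error of its vertex over these pieces sum to at least $\theta^2/(2\Lambda)$.

Each combination of a vertex and a dyadic interval arises at most once, and the vertex is not refreshed in that interval. The dyadic intervals contained in the $w$ rounds have total length at most $\Lambda w$. Summing \eqref{eq:drift} over them gives
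\[g\cdot\frac{\theta^2}{2\Lambda}\le8\Lambda^2B^2w.\]
Hence $g\le w/(4\Lambda)\le w/8$.
\end{proof}

It remains to show that the output stays accurate between rounds and during them.

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Assume the event of Lemma~\ref{lem:adjacency}. By Lemmas~\ref{lem:backlog} and~\ref{lem:degree},
\[\deg_{F_t}(v)=p\,(\deg_{S_t}(v)+\delta_t(v))\le p\,(\Delta+32\Lambda b+16\Lambda^4\beta\Delta)\le2k.\]
During block $t+1$ we have $P\subseteq F_{t-1}\cup F_t$, so the output has at most $4k$ edges at each vertex.

\textbf{Accuracy.} During the first block the output is empty and $\|L_G\|\le2b\le\eta\Delta$. Now fix a moment in block $t+1$, with $t\ge1$, and let $G$ be the current graph. Then
\[L_H-L_G=\underbrace{p^{-1}L_{F_{t-1}}-L_{S_{t-1}}}_{M_1}+\underbrace{L_{S_{t-1}}-L_G-p^{-1}L_{P\setminus G}}_{M_2}+\underbrace{p^{-1}(L_P-L_{F_{t-1}})}_{M_3}.\]
The first term equals $\diag(\delta_{t-1})-X_{t-1}$, so $\|M_1\|\le17\Lambda^4\beta\Delta$.

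The second term is the cost of using an old sample. Call a pair \emph{unsettled} if $S_{t-1}$ and $G_{t-1}$ differ on it, or if it has been updated since the end of block $t-1$. Each vertex lies in at most $32\Lambda b+2b\le34\Lambda b$ unsettled pairs. On all other pairs $S_{t-1}$, $S_t$, and $G$ agree. Since $P\subseteq S_{t-1}\cup S_t$, the matrix $M_2$ is a Laplacian with signed weights supported on unsettled pairs. Each weight has absolute value at most $2/p$. Bounding the norm by the largest absolute row sum gives $\|M_2\|\le136\Lambda b/p\le\beta\Delta$.

The third term comes from the round in progress. Group the changes made so far to $P$ by their owner $v\in R_t$. The changes owned by $v$ form a star with at most $4k$ edges. Let the vector $y$ be $+1$ on the leaves of added edges, $-1$ on the leaves of removed edges, and $0$ elsewhere. The signed Laplacian of this star is
\[\Big(\sum_uy_u\Big)\one_v\one_v^\top+\diag(y)-(\one_vy^\top+y\one_v^\top),\]
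and its norm is at most $|\sum_uy_u|+1+2\sqrt k$. Removals and additions alternate, so $|\sum_uy_u|$ exceeds its final value by at most $1$. At most $2\Lambda$ pairs at $v$ have a different owner. The final value is thus at most
\[|\deg_{F_t}(v)-\deg_{F_{t-1}}(v)|+2\Lambda\le p\,(32\Lambda^4\beta\Delta+34\Lambda b)+2\Lambda.\]
By \eqref{eq:params}, the contribution of one star to $M_3$ has norm at most
\[32\Lambda^4\beta\Delta+34\Lambda b+\frac{2\Lambda+2+2\sqrt k}{p}\le32\Lambda^4\beta\Delta+\beta\Delta+3\beta\Delta\le33\Lambda^4\beta\Delta.\]
There are at most $2\Lambda$ stars. Altogether,
\[\|L_H-L_G\|\le(17\Lambda^4+1+66\Lambda^5)\beta\Delta\le100\Lambda^5\beta\Delta=\eta\Delta.\]

\textbf{Update time.} We store all sets and lists in balanced search trees, and create entries only when they are first needed. The background computation keeps its own copy of $G_t$, the pairs on which $S_t$ differs from it, the sample, and the vertices ordered by $c_t$ and by $|\delta_t|$. It finds $R_t$ by inspecting the marks of at most $\Lambda$ rounds.

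A round first reads its $b$ updates. At each $v\in R_t$, it then corrects at most $34\Lambda b\le k$ outdated pairs and discards at most $2k$ sampled edges. To resample, it selects each entry of the adjacency list of $v$ with probability $p$, using geometrically distributed skips, and keeps the selected edges that $v$ owns.\footnote{A skip can be computed in $\tO(1)$ time from the first $O(\log n)$ bits of a uniform real number. The result differs from the exact one with probability $1/\poly(n)$, which we include in the failure probability.} By Theorem~\ref{thm:freedman} with $d=1$, with high probability no such selection ever has more than $2k$ entries.

A round therefore takes $\tO(k)$ time, including the changes to $P$. We spread it over the $b=\Theta(\beta k/\Lambda)$ updates of a block, at a cost of $\tO(1/\eta)$ each. Maintaining $P\cap G$ takes one lookup per change to $P$ or $G$.
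\end{proof}

\subsection{Arbitrary degrees}

We remove the degree bound by splitting vertices. A related reduction to nearly uniform degrees appears in~\cite{BBG}.

\begin{lemma}[Arbitrary degrees]\label{lem:additive}
Let $\eta\in(0,1)$. There is an algorithm that, with high probability, maintains a reweighted subgraph $\tilde\Gamma$ of an adaptively updated unweighted graph $\Gamma$ such that
\[|x^\top(L_{\tilde\Gamma}-L_\Gamma)x|\le\eta\sum_v\deg_\Gamma(v)\,x_v^2\qquad\text{for all }x.\]
It spends $\tO(1/\eta)$ time on every update. Whenever $\Gamma$ has $n'$ non-isolated vertices, $\tilde\Gamma$ has $\tO(n'/\eta^2)$ edges.
\end{lemma}

\begin{proof}
Keep the edges at each vertex $v$ in positions $1,\ldots,\deg_\Gamma(v)$. A new edge goes at the end, and the last edge fills the gap left by a deletion. Suppose that $\{u,v\}$ has position $i_u$ at $u$ and $i_v$ at $v$. Let $j=\lfloor\log\min\{i_u,i_v\}\rfloor$. We place the edge in a graph $\Gamma_j$, where it joins the copies $(u,\lfloor i_u/2^j\rfloor)$ and $(v,\lfloor i_v/2^j\rfloor)$.

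There are at most $\Lambda$ graphs $\Gamma_j$, and $\Gamma_j$ has maximum degree at most $2^j$. An update to $\Gamma$ moves at most two other edges, so it causes at most five updates to these graphs. We perform the deletions first, which preserves the degree bounds. Each $\Gamma_j$ has $\poly(n)$ vertices and updates. We apply Lemma~\ref{lem:core} to it with $\Delta=2^j$ and error $\eta/\Lambda$, and let $\tilde\Gamma$ be the union of the outputs.

Given $x$, assign the value $x_v$ to each non-isolated copy of $v$, and $0$ to the isolated copies. In $\Gamma_j$, the vertex $v$ has at most $\lfloor\deg_\Gamma(v)/2^j\rfloor$ non-isolated copies. The error due to $\Gamma_j$ is therefore at most
\[\frac\eta\Lambda\cdot2^j\sum_v\left\lfloor\frac{\deg_\Gamma(v)}{2^j}\right\rfloor x_v^2\le\frac\eta\Lambda\sum_v\deg_\Gamma(v)\,x_v^2.\]
Summing over $j$ proves the inequality. For the size, every edge of $\Gamma_j$ has an endpoint of the form $(v,1)$. At most $n'$ such copies are non-isolated, and each has $\tO(\eta^{-2})$ output edges.
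\end{proof}

\section{Bounded Change in Expanders}\label{sec:change}

We next show that one deletion requires only $\tO(1)$ evictions from an expander. Let $Z$ be a $\phi$-expander on at most $n$ vertices, and let $\ell=\lceil8\phi^{-2}\ln n\rceil$. Our walks move on the \emph{edges} of $Z$. One move picks a uniformly random endpoint of the current edge, and then a uniformly random edge of $Z$ at that endpoint. Walks always use the original graph $Z$, including its deleted and evicted edges.

When an edge $e\in Z$ is deleted, we run $\rho$ independent walks of length $j$ from $e$, for every $j=0,\ldots,\ell$. We \emph{evict} the last edge of each walk. In particular, $e$ itself is evicted.

\begin{lemma}\label{lem:evict}
Let $\rho$ be a sufficiently large multiple of $\lceil\log n\rceil$, and let an adaptive adversary delete edges of $Z$. With high probability, the following holds initially and after every deletion. Let $D$ be the set of deleted edges and $K$ the set of edges not yet evicted. For every vector $x$ there is $\mu\in\R$ such that
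\[\sum_v\deg_K(v)\,(x_v-\mu)^2\le16(\ell+1)^2\cdot x^\top L_{Z\setminus D}\,x.\]
\end{lemma}

\begin{proof}
Let $N$ be the unsigned vertex--edge incidence matrix of $Z$. The transition matrix of the walk is $Q=\frac12N^\top D_Z^{-1}N$, which is symmetric, positive semidefinite, and doubly stochastic. Since $NN^\top=D_Z+A_Z$, its nonzero eigenvalues are those of $\frac12(I+D_Z^{-1/2}A_ZD_Z^{-1/2})$. By Fact~\ref{fact:cheeger}, all eigenvalues of $Q$ but the largest lie in $[0,1-\phi^2/4]$. As $|Z|\le n^2/2$, all edges $f,f'$ satisfy
\begin{equation}\label{eq:mix}
Q^\ell(f,f')\ge\frac1{|Z|}-e^{-\ell\phi^2/4}\ge\frac1{|Z|}-\frac1{n^2}\ge\frac1{2|Z|}.
\end{equation}

Define the \emph{damage} of an edge $f$ as
\[h(f)=\sum_{e\in D}\sum_{j=0}^\ell Q^j(f,e).\]
It bounds the probability that a walk of length $\ell$ from $f$ meets $D$. Given the past and the next deleted edge $e$, the probability that no new walk ends at $f$ is
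\[\prod_{j=0}^\ell\big(1-Q^j(e,f)\big)^\rho\le\exp\Big(-\rho\sum_{j=0}^\ell Q^j(f,e)\Big).\]
The sum in the exponent is exactly the increase in $h(f)$. Hence the quantity that equals $\exp(\rho h(f))$ while $f\in K$, and $0$ afterwards, is a supermartingale with initial value $1$. By Markov's inequality, after any fixed number of deletions,
\[\Pr[f\in K\text{ and }h(f)\ge1/8]\le e^{-\rho/8}.\]
There are at most $n^2$ edges and at most $n^2$ deletions. So with high probability, every $f\in K$ has $h(f)<1/8$ at all times. Assume this event.

Given $x$, let $\mu$ be a median of the numbers $(x_u+x_v)/2$ over the edges $\{u,v\}\in Z$. For $e=\{u,v\}$, let $g(e)=|x_u-x_v|$ if $e\notin D$, and let $g(e)=0$ if $e\in D$. Fix $f\in K$ and an endpoint $v$ of $f$. By symmetry, suppose that $x_v\ge\mu$.

Consider a walk $f=f_0,f_1,\ldots,f_\ell$. At least half of the edges of $Z$ have an endpoint of value at most $\mu$. By \eqref{eq:mix}, $f_\ell$ is such an edge with probability at least $1/4$. With probability at least $1/8$, this happens and the walk also avoids $D$. In that case the walk contains a path in $Z\setminus D$ from $v$ to a vertex of value at most $\mu$, so $x_v-\mu\le\sum_jg(f_j)$. Applying Cauchy--Schwarz and taking expectations, we get
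\[\frac18(x_v-\mu)^2\le(\ell+1)\sum_{j=0}^\ell\sum_{e\in Z}Q^j(f,e)\,g(e)^2.\]
Sum this over all $f\in K$ and both endpoints of each. The columns of $Q^j$ sum to $1$, and $\sum_eg(e)^2=x^\top L_{Z\setminus D}\,x$, so the lemma follows.
\end{proof}

\section{Proof of the Main Result}

We can now state Theorem~\ref{thm:short} in full.

\begin{theorem}[Main result, full version of Theorem~\ref{thm:short}]\label{thm:main}
Fix a constant $c\ge1$ and let $\eps\in(0,1)$. Let $G$ be an initially empty graph on $n$ vertices that undergoes at most $n^c$ edge insertions and deletions, with positive integer weights at most $n^c$. There is a randomized algorithm that explicitly maintains a graph $H$ such that, against any adaptive adversary, with probability at least $1-n^{-c}$, all of the following hold for every update:
\begin{itemize}
\item after the update, $H$ is a $(1\pm\eps)$-spectral sparsifier of $G$;
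\item $H$ has $O(n\eps^{-2}\polylog n)$ edges;
\item the update takes $O(\eps^{-1}\polylog n)$ time, and so it inserts, deletes, or reweights at most that many edges of $H$.
\end{itemize}
\end{theorem}

\paragraph{Implementation notes for Algorithm~\ref{alg:main}.}
For every step we keep a list of the edges stamped in that step. For every edge object we keep its current stamp and the time of its deletion, if any. A job extracts $E_{q,r}$ from $q$ of these lists, and later updates do not change the result. The home of an edge changes in step $t$ only if the edge is stamped in that step, or if its stamp is $t-2q$ for a power of two $q\ge2$. We find all such edges by scanning $O(\log m)$ lists.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write the weights in binary, so that $L_G=\sum_i2^iL_{G^{(i)}}$ for $O(\log n)$ unweighted graphs $G^{(i)}$. The corresponding weighted sum of sparsifiers of the $G^{(i)}$ is a sparsifier of $G$. We may therefore assume that $G$ is unweighted, and we run Algorithm~\ref{alg:main}. We use three assumptions, which we justify below.
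\begin{enumerate}
\item Every job obtains a partition as in Corollary~\ref{cor:decomp}, within the time bound stated there.
\item The conclusion of Lemma~\ref{lem:evict} holds for every cluster.
\item The conclusion of Lemma~\ref{lem:additive} holds for $\Aadd$.
\end{enumerate}
For each $q$, at most four jobs are live in a step. So at most $4\log m$ jobs are live in total.

\textbf{Correctness under the assumptions.}
Fix the end of step $t$. Consider a present edge $e$ with stamp $s\le t-4$, and let $(q,r)$ be the job that defines its home. We have $r-q<s\le r$ and $2q\le t-s<4q$, and hence $r+q<t<r+4q$. This job is thus live, has built its clusters, and has replayed all of the updates $r+1,\ldots,t$. The edge $e$ was stamped in step $s$ and has been present ever since, so $e\in E_{q,r}$. The job has not evicted $e$, since that would have given $e$ a stamp larger than $r$.

Let $Z$ be a cluster that is the home of some edge, and let $D(Z)$ and $K(Z)$ be its sets from Lemma~\ref{lem:evict}. We have shown that all edges with home $Z$ lie in $K(Z)$. Also $Z\setminus D(Z)\subseteq G$, because the job of $Z$ has replayed every deletion. Clusters of one job are edge-disjoint. Summing over the clusters that are homes, we obtain for every $x$
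\begin{equation}\label{eq:overlap}
\sum_Zx^\top L_{Z\setminus D(Z)}\,x\le4\log m\cdot x^\top L_Gx.
\end{equation}

Fix $x$. For each of these clusters, take $\mu_Z$ from Lemma~\ref{lem:evict} and set $\hat x_{(v,Z)}=x_v-\mu_Z$. Set all other coordinates of $\hat x$ to $0$. Every edge of $G$ is either in the buffer, where it is kept exactly, or is represented exactly once in $\Gamma$. In the latter case, $\hat x$ and $x$ have the same difference across it. Let $\tilde\Gamma$ be the output of $\Aadd$. Then
\begin{align*}
|x^\top(L_H-L_G)x|&=|\hat x^\top(L_{\tilde\Gamma}-L_\Gamma)\hat x|\\
&\le\eta\sum_Z\sum_v\deg_{K(Z)}(v)\,(x_v-\mu_Z)^2&&\text{by Assumption 3}\\
&\le16\eta(\ell+1)^2\sum_Zx^\top L_{Z\setminus D(Z)}\,x&&\text{by Assumption 2}\\
&\le64\eta(\ell+1)^2\log m\cdot x^\top L_Gx&&\text{by \eqref{eq:overlap}.}
\end{align*}
The last expression equals $\eps\cdot x^\top L_Gx$ by the choice of $\eta$.

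\textbf{The assumptions hold.}
In one step, each live job replays at most two updates. The number of edges stamped in a step is therefore always at most
\[\nu=1+8\rho(\ell+1)\log m=\tO(1).\]
By the implementation notes, each step causes $O(\nu\log m)$ updates to $\Gamma$. There are at most $m$ jobs, each with at most $n^2$ clusters. Hence $\Gamma$ has $\poly(n)$ possible vertices and $\poly(n)$ updates, and Lemma~\ref{lem:additive} gives Assumption 3 with high probability.

The input of a job is fixed before the job draws any random bits. Corollary~\ref{cor:decomp} thus applies even though the adversary watches the computation. Likewise, each cluster is fixed before its first walk, so Lemma~\ref{lem:evict} applies to it. A union bound over the polynomially many jobs and clusters gives Assumptions 1 and 2.

\textbf{Size and update time.}
By Assumption 1, $\Gamma$ has $O(n\log n\log m)$ non-isolated vertices at the end of each step. The buffer has at most $4\nu$ edges. Since $1/\eta=\tO(1/\eps)$, Lemma~\ref{lem:additive} shows that $H$ has $\tO(n/\eps^2)$ edges.

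Job $(q,r)$ reads at most $\nu q$ list entries. It builds its clusters and their adjacency lists in time $\tO(\nu q)$, which is $\tO(1)$ in each of its first $q/2$ steps. Replaying a deletion takes $O(\rho\ell^2)=\tO(1)$ moves of random walks. There are $O(\log m)$ live jobs, so together they take $\tO(1)$ time per step. Finally, each step passes $\tO(1)$ updates to $\Aadd$, and each of them takes $\tO(1/\eps)$ time.
\end{proof}

Randomness is needed only for speed. The following argument is the standard one for adaptive adversaries, due to Ben-David et al.~\cite{BBKTW}.

\begin{corollary}[Deterministic recourse]\label{cor:det}
In the setting of Theorem~\ref{thm:main}, a deterministic online algorithm with unrestricted running time can maintain a $(1\pm\eps)$-spectral sparsifier with $\tO(n/\eps^2)$ edges and $\tO(1/\eps)$ changes after every update.
\end{corollary}

\begin{proof}
Consider the game in which one player chooses updates and the other answers each with a graph $H$. The weights of $H$ must be polynomially bounded integers, as they are in our algorithm, where $\Delta$ and $k$ are powers of two. The second player wins if the accuracy, size, and recourse bounds of Theorem~\ref{thm:main} always hold. This is a finite game of perfect information, so one player has a deterministic winning strategy, and exhaustive search finds it. A winning strategy for the first player would defeat our randomized algorithm with probability $1$, contradicting the theorem.
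\end{proof}

\end{document}
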